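# Simple Fusion Systems at Large Primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how simple saturated fusion systems arise at every sufficiently large prime $p$, with no restriction on rank, class or order. Such a system comes from a group of Lie type in characteristic $p$, from an alternating or linear group, or from Ruiz's construction, or else its Sylow group is essentially a uniserial tower of normalizers over a single obstruction to pushing up.

## 1. Introduction

Saturated fusion systems axiomatize the way a finite group conjugates the subgroups of a Sylow $p$-subgroup. Those which come from no finite group are *exotic*. At odd primes many exotic systems are known, and it is a long-standing problem to explain how they arise [AKO, §III.7]. Many contain a *pearl*, an essential subgroup $p^2$ or $p^{1+2}_+$ [Gra]. Van Beek [vB] found examples, related to the Thompson group and the Monster, in which $SL_2(p^2)$ plays the part of $SL_2(p)$. He suggested that both kinds belong to a wider class, analogous to Aschbacher's obstructions to pushing up [As].

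We prove that at large primes these obstructions are the only source of simple exotic systems, and we find how they can occur.

A *block* is a perfect group $K$ such that $K/O_p(K)≅SL_2(q)$ and $O_p(K)/Z(K)$ is the natural module, where $q$ is a power of $p$. An *obstruction* in a fusion system $\mathcal F$ on $S$ is a local group built from commuting blocks (Definition 3.2). We call $\mathcal F$ *uniserial* if it has an obstruction and $S$ has a normal subgroup $S_0$ with the following property. Up to conjugacy, every obstruction $G$ has a single block, $E=O_p(G)$ lies in $S_0$, and

- $S/S_0$ is cyclic of order dividing $\log_pq$;
- in the normalizer tower $E=E_1<E_2<\dots<E_m=S_0$, every factor is elementary abelian of order $q$, except that the last may be smaller.

Our main result is proved via Theorems 4.4, 6.5 and 7.2.

**Theorem A.** *There is a constant $p_0$ such that, for $p≥p_0$, every simple saturated fusion system $\mathcal F$ on a non-abelian $p$-group $S$ satisfies one of the following:*

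1. *$\mathcal F$ is the fusion system of a simple group of Lie type in characteristic $p$;*
2. *$\mathcal F$ is the fusion system of $\mathrm{Alt}(pn)$, or of $PSL_n(r)$ with $r≡1\pmod p$, where $n≥2p$;*
3. *$\mathcal F=O^{p'}(\mathcal F_S(GL_{en}(r)))$, where $r$ has order $e>1$ modulo $p$ and $n≥2p$;*
4. *$\mathcal F$ is uniserial.*

The systems in (3) are those of Ruiz [Ru], and are exotic for $e≥3$. So every simple exotic system at a large prime is uniserial or one of Ruiz's. We also obtain the following, in which $K^∞$ is Glauberman's functor.

**Theorem B.** *If such an $\mathcal F$ has an obstruction, then it is generated by its obstructions and $N_{\mathcal F}(K^∞(S))$.*

Earlier classifications restrict the group $S$ [COS, GP, GPSvB], or assume a parabolic system [On]. Outcome (4) is a structure theorem and not a list. It contains the systems with pearls on groups of maximal class [Gra, GP] and the polynomial systems [CP, GPSvB]. We have not computed $p_0$. Some bound is needed, as the pruned Monster system of [vB] shows at $p=5$.

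We use the classification of finite simple groups. Lemma 2.3 is a result of Hall–Higman type, and Lemma 2.4 is a large-prime relative of results in [COS, Cr2]. Section 4 follows the local approach of Tits. Section 5 develops ideas from Héthelyi's soft subgroups [He] and Grazian's pearls. Our notation for fusion systems is that of [AKO].

## 2. Preliminaries: Groups

Throughout, $p$ is large. A group is *of Lie type* if it is a central product of quasisimple groups of Lie type in characteristic $p$. The *degree* of an element on a module is the degree of its minimal polynomial. We use two facts without reference.

- A $p$-element acting non-trivially on a $p'$-subgroup of a linear group in characteristic $p$ has degree at least $p-1$ (Hall–Higman).
- An overgroup of a Sylow $p$-subgroup in a group of Lie type lies between a parabolic subgroup $\mathcal P$ and $O^{p'}(\mathcal P)$ [GLS, 2.6.7]. In particular, $p$-solvable overgroups normalize the Sylow subgroup.

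Fix a generator $λ$ of $\mathbb F_p^×$, and let $h$ of order dividing $p-1$ act on a $p$-group. A factor on which $h$ acts as $λ^s$ has *weight* $s$. The group is generated by *eigen-elements*, that is, generators of $h$-invariant cyclic subgroups. If $g$ is an eigen-element of weight $j$, the augmentation ideal of $\mathbb F_p⟨g⟩$ is generated by an operator shifting weights by $j$. Weights add along the lower central series.

When all weights lie in a bounded interval we treat them as integers. Then $h$ permutes no direct summands non-trivially, and is linear whenever it is semilinear over an extension field. For otherwise its eigenvalues would contain a coset of a non-trivial group of roots of unity. If $h$ has at most three weights, the same conclusion holds for $h^6$.

**Theorem 2.1** ([Gl, §12]; see also [Fl]). *For a $p$-group $T$, the subgroup $K^∞(T)$ is characteristic, self-centralizing, and contains every abelian normal subgroup. Suppose $G$ has characteristic $p$, $T∈\mathrm{Syl}_p(G)$, and $K^∞(T)$ is not normal in $G$. Then some element of $T∖O_p(G)$ has degree at most $4$ on every chief factor in $O_p(G)$, and some element of $T$ has degree $2$ on one of them.*

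A group $G$ is a *minimal parabolic* if its Sylow $p$-subgroup $T$ is non-normal and lies in a unique maximal subgroup. A normal subgroup of $G$ then either contains $O^p(G)$ or meets $T$ inside $O_p(G)$.

**Theorem 2.2.** *Let $G$ be a minimal parabolic of characteristic $p$. Either a self-centralizing characteristic subgroup of $T$ is normal in $G$, or $O^p(G)$ is a central product of blocks permuted transitively by $T$.*

*Proof.* Let $C$ be the largest characteristic subgroup of $T$ normal in $G$. If $O^p(G)$ acts non-trivially on $C$, then $C_T(C)⊴G$, so $C_T(C)≤C$. Otherwise $G/C$ has characteristic $p$ and normalizes no non-trivial characteristic subgroup of $T/C$. The local $C(G,T)$-theorem [BHS] then makes $O^p(G/C)$ a product of blocks, and these lift through the central extension. ∎

**Lemma 2.3.** *Fix $c$. Let $Γ$ be a completely reducible linear group in characteristic $p$, and $g≠1$ a $p$-element of degree at most $c$. Then $⟨g^Γ⟩$ is of Lie type, and its long root elements have degree at most $c$.*

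*Proof.* The element $g$ centralizes $O_{p'}(Γ)$, normalizes each component, and induces no field automorphism. Suppose it acts non-trivially on a component $K$ not of Lie type. Then $K$ is not sporadic. If $K$ is alternating, we pass to $\mathrm{Alt}(p)$ or its double cover.

Otherwise $K$ has rank $ℓ$ over a field $\mathbb F_s$ of another characteristic. As $g$ lies in no proper parabolic subgroup, its connected centralizer is a torus $\mathsf T$. If $O_p(\mathsf T)$ is non-cyclic, it contains a singular element. We then pass to a component of the centralizer of that element, and repeat. If $O_p(\mathsf T)$ is cyclic, it is a Sylow subgroup unless $K$ has type $PSL_p^±(s)$ with $p\mid s∓1$. In that case $g$ has a commuting conjugate $g'$ such that $g^{-1}g'$ is diagonal, and we pass to this element and a subgroup $SL_2(s)$.

So we may assume that $K$ is irreducible, $g∈K$ has degree less than $2c$, and $\mathsf T=C_K(g)$ is abelian and contains a cyclic Sylow subgroup. As $g$ has no free Jordan block, Green correspondence shows that the module is indecomposable for $N_K(⟨g⟩)$. Its dimension is therefore at most $2c|\mathsf T|/p$. This is bounded in the alternating case and is $O(s^ℓ/p)$ otherwise, contrary to the lower bounds of [LS].

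So $g$ lies in a product of components of Lie type. Long root elements lie in the closure of every non-trivial unipotent class of the algebraic group, which gives the last claim. ∎

The *heart* for $\mathrm{Alt}(n)$ is the non-trivial composition factor of its permutation module.

**Lemma 2.4.** *In a linear group in characteristic $p$, let $X$ be elementary abelian of order $p^f$, acting faithfully on a quasisimple subgroup $K$. Suppose that each $x∈X^\#$ has $\operatorname{rank}(x-1)≤2fp$, and that some element normalizing $K$ conjugates each $x$ to $x^{λ^{-6}}$. Then $K$ is of Lie type, or $K=\mathrm{Alt}(n)$ and every non-trivial composition factor is the heart.*

*Proof.* Suppose $K$ has rank $ℓ$ over $\mathbb F_{r^a}$, with $r≠p$. Since $x$ is conjugate to so many powers, it is inner-diagonal, and its eigenvalues on the adjoint module give $p=O(aℓ^2)$. Also $f=O(ℓ)$, and $O(ℓ)$ conjugates of $x$ generate a group containing $K$ [GS]. So $K$ has a non-trivial module of dimension $O(aℓ^4)$. By [LS] this bounds $aℓ$, and hence $p$.

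If $K$ is alternating of degree $n≥fp$, a $p$-cycle is a quotient of two conjugates of $x$, and at most $3n/p$ such cycles generate $K$. Non-trivial factors thus have dimension at most $12n^2/p$. By [Ja, Wa] they are hearts. ∎

## 3. Preliminaries: Fusion Systems

From now on $\mathcal F$ is as in Theorem A. We work in a centric linking locality [Ch], and write $G(P)$ for the normalizer in it of a centric subgroup $P$. A *local group* is a subgroup of some $G(P)$ containing $P$. It has characteristic $p$, and we conjugate freely to place a Sylow subgroup in $S$.

Put $G_0=G(K^∞(S))$. By Theorem 2.1, every $p$-solvable local group containing $S$ lies in $G_0$.

**Lemma 3.1.** *Let $W$ be centric, $T∈\mathrm{Syl}_p(G(W))$, and let $C≤W$ be normal and self-centralizing in $T$. Then $C$ is centric.*

*Proof.* Conjugate so that $C$ is fully normalized and $T≤N_S(C)$. Then $N_{C_S(C)}(W)≤C_T(C)≤W$, so $C_S(C)≤W$. ∎

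**Definition 3.2.** An *obstruction* is a local group $G=K_1⋯K_kT$, where $T∈\mathrm{Syl}_p(G(O_p(G)))$ and the $K_i$ are commuting blocks permuted transitively by $T$.

A *node* is a perfect subnormal subgroup $Y$ of a local group $G_Y=⟨Y,S⟩$ such that $Y/O_p(Y)$ is quasisimple of type $A_1$ or ${}^2A_2$ in characteristic $p$.

For a node put $B_Y=S∩Y$, $Q_Y=O_p(Y)$ and $U_Y=B_Y/Q_Y$. Let $S_Y$ consist of the elements of $S$ normalizing every $S$-conjugate of $Y$. Let $θ_Y∈N_Y(B_Y)$ be the value at $λ$ of the coroot of $Z(U_Y)$. We call $Y$ *$c$-small* if the weights of $θ_Y$ on $B_Y$ lie in $[-c,c]$.

**Lemma 3.3.** *A node not contained in $G_0$ is $3$-small, and has a natural chief factor if it has type $A_1$. If $Y$ is an $18$-small node and $θ=θ_Y$, then the following hold.*

1. *$Q_Y/[Q_Y,B_Y]$ has only negative weights, $B_Y=[S_Y,θ]$, and $θ∈G_0$.*
2. *Let $Ω∋θ$ be an abelian group of exponent dividing $p-1$ acting on $B_Y$. For each weight $ρ$ of $Ω$ on $Z(U_Y)$, the reflection $μ↦μ-μ(θ)ρ$ permutes the weights of $Ω$ on $Q_Y$, with multiplicities.*

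*Proof.* The first sentence follows from Theorem 2.1, Lemma 2.3 and Steinberg's tensor product theorem.

We have $Q_Y=[Q_Y,Y]$, and the $U_Y$-coinvariants of a non-trivial chief factor have negative weight. A $B_Y$-invariant functional of weight $0$ on $Q_Y/Φ(Q_Y)$ would generate a module with a trivial quotient. Its transfer to $Y$ would then be a non-zero invariant functional, which is impossible. This gives the first two parts of (1). The third holds because $S⟨θ^S⟩$ is $p$-solvable.

Thus $Q_Y$ is the normal closure in $B_Y$ of the eigen-elements of negative weight, so $Ω$ normalizes it. Let $u∈Z(U_Y)$ have weight $ρ$, with shift operator $e$. Then $u$ and $θ$ lie in a subgroup of type $SL_2(p)$, whose composition factors are small symmetric powers. So on the factors of the lower $p$-central series of $Q_Y$, the map $e^s$ is a bijection from $θ$-weight $-s$ to $θ$-weight $s$. This proves (2). ∎

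**Proposition 3.4.** *$\mathcal F$ is generated by $G_0$, the groups $G_Y$ for nodes $Y≰G_0$, and one conjugate of each obstruction.*

*Proof.* We use Alperin's theorem and downward induction on the order of an essential subgroup $P$. It suffices to treat a minimal parabolic $G_1≤G(P)$ over $N_S(P)$ which is not in the strongly $p$-embedded subgroup. Then $O_p(G_1)=P$.

Choose a local group $G≥G_1$ with Sylow subgroup $T≥N_S(P)$ as large as possible, and then with $G$ minimal. So $G=⟨G_1,T⟩$. If $G$ normalizes a self-centralizing characteristic subgroup of $T$, then $T=S$ by Lemma 3.1. We may therefore assume that $K^∞(T)$ is not normal in $G$.

By Theorem 2.1 and Lemma 2.3 there is $N⊴G$ with $N/O_p(G)$ of Lie type. If $O^p(G_1)≰N$, then $N_{T∩N}(P)≤P$, so $T∩N=P∩N⊴G$, which is false. Hence $G=NT$.

As $P$ is radical, the Borel–Tits theorem shows that $P∩N$ is the unipotent radical of a parabolic subgroup, which is not a Borel subgroup. The group $P$ permutes the components of the Levi factor, and stabilizers induce only field automorphisms. Each orbit of components contributes a normal subgroup of $N_G(P)/P$ of the same Lie rank as its members. Since $N_G(P)/P$ has a strongly $p$-embedded subgroup, there is one orbit and it has rank one.

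By minimality, $T$ is transitive on the simple roots of $N/O_p(G)$. So $G$ is a minimal parabolic whose components have rank one. If $T=S$, then $G=G_Y$ for a node $Y$. Otherwise $G$ is an obstruction by Theorem 2.2. Any conjugate of $G$ will serve, since morphisms defined on $N_S(P)$ are covered by induction. ∎

**Lemma 3.5.** *If $C≠1$ is strongly closed, then $C_{\mathcal F}(C)$ has no non-trivial $p'$-automorphisms.*

*Proof.* Let $\mathcal E=O^p(C_{\mathcal F}(C))$, supported on $T$. Let $P$ be essential with $C≰P$, chosen so that $C_1=P∩C$ is fully normalized. Let $J$ be the normal closure of $\mathrm{Aut}_C(P)$ in $\mathrm{Aut}_{\mathcal F}(P)$. It centralizes $P/C_1$. Two normal subgroups of $\mathrm{Out}_{\mathcal F}(P)$ of order divisible by $p$ meet in another such subgroup. Hence $C_S(C_1)≤P$.

Put $C_2=N_C(C_1)$, and let $\mathcal D$ be the saturated system of morphisms acting on $C_1$ as elements of $C_2$. A $p'$-automorphism in $\mathcal D$ of a subgroup $P'≥C_1$ centralizes $C_1$, and hence $P'∩C_2$. So the strongly closed subgroup $C_2$ lies in every essential subgroup of $\mathcal D$, and centralizes the hyperfocal subgroup of $\mathcal D$.

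In particular $C_2$ centralizes the hyperfocal subgroup of $C_{\mathcal F}(C_1)$. That subgroup contains $T$ and is $\mathrm{Aut}_{\mathcal F}(P)$-invariant, so $J$ centralizes $T$. By the Frattini argument, $\mathcal F$ is generated by $N_{\mathcal F}(C)$ and such groups $J$. So $\mathcal E$ is weakly normal, and $O^{p'}(\mathcal E)⊴\mathcal F$ by [Cr1]. Simplicity gives $T=1$. ∎

## 4. Fusion Systems without Obstructions

In this section $\mathcal F$ has no obstruction, so no node is a block.

**Lemma 4.1.** *Let $Y$ be an $18$-small node.*

1. *In a local group $G≥G_Y$, the normal closure of $Y$ is of Lie type modulo $O_p(G)$, and $Y$ belongs to one of its simple roots.*
2. *If $P⊴S$ is centric and contains $B_Y$, then $G_Y$ and $G(P)$ lie in a common local group, and every $G(P)$-conjugate of $Y$ is a node.*

*Proof.* The group $B_Y$ is generated by eigen-elements of non-zero weight. These have bounded degree on the chief factors of $G$, since $θ_Y∈G$. So (1) follows from Lemma 2.3.

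By Theorem 2.2, $Y$ normalizes a self-centralizing characteristic subgroup $C$ of $P$. Then $CC_S(C)$ is centric and is normal in both $G_Y$ and $G(P)$. In its normalizer, let $N$ be the normal closure of $Y$. A simple root occurring in the Levi factor of $G(P)∩N$ is neither equal nor adjacent to that of $Y$, because $B_Y≤P$. So $G(P)∩N$ normalizes $Y$. The Frattini argument now gives (2). ∎

Let $\mathcal Y_0$ be the set of nodes outside $G_0$. It is non-empty, as $O_p(\mathcal F)=1$. By Lemma 2.3, the groups $B_Y$ with $Y∈\mathcal Y_0$ have normal closure of Lie type in $G_0/O_p(G_0)$, with long root elements of degree at most $7$. Let $\mathcal Y_1$ be the set of nodes of this normal closure. They are $18$-small.

Put $\mathcal Y=\mathcal Y_0∪\mathcal Y_1$ and $T=⟨B_Y:Y∈\mathcal Y⟩$. If $P⊴S$ is centric and contains $T$, then $G(P)$ contains no member of $\mathcal Y_0$, so $G(P)≤G_0$. By Lemma 4.1, $G(P)$ permutes $\mathcal Y$. Take $P=TO_p(G_0)$. Then $G_0$ is generated by $\mathcal Y_1$ and $G(P)$, and each $θ_Y$ lies in $G(P)$.

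By Lemma 4.1, the conjugates of a node $Y'$ under $θ_Y$ belong to simple roots of one group of Lie type. Since $θ_Y$ has bounded weights, it normalizes $Y'$ and induces a diagonal automorphism. Hence $B_Y=[B_Y,θ_Y]$ acts on $Y'/Q_{Y'}$ by inner automorphisms.

We may therefore choose the $θ_Y$ to generate an abelian group $Θ$ normalizing $T$. We index nodes by the weight $α$ of $Θ$ on $Z(U_Y)$, and put $T_α=O_p(Y_αT)$.

**Lemma 4.2.** *Distinct nodes have distinct weights, and $(β(θ_α))$ is a Cartan matrix of finite type. Moreover, for nodes $Y,Y'∈\mathcal Y$, either $G_Y$ and $G_{Y'}$ lie in a common local group, or $Y$ and $Y'$ both centralize the largest subgroup $N≤S$ normal in these two groups.*

*Proof.* If both nodes act non-trivially on $N$, then $C_S(N)$ is normal in both groups, so $N$ is centric. If only $Y'$ does, then $B_Y≤C_S(N)≤O_p(G_{Y'})$ and Lemma 4.1 applies. This proves the last claim. It follows that distinct nodes have distinct subgroups $T_α$, since otherwise $Q_Y≤N$ and the nodes would belong to the same simple root in a common local group.

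The only positive $θ_α$-weight on $T/Φ(T)$ comes from $U_α$. So $β(θ_α)≤0$ for distinct nodes.

Define $(x,y)=\sum μ(x)μ(y)$ on the real span of the $θ_α$, summing over the weights $μ$ of $T$. By Lemma 3.3 this positive semidefinite form is invariant under the reflections, and $\sum μ(θ_α)>0$ for each $α$. If the form were degenerate, it would have a null vector $x≠0$ with non-negative coordinates. Then every $μ(x)=0$, although $\sum μ(x)>0$. ∎

So $S$ permutes the connected components of the diagram, and the stabilizer of a component fixes its nodes.

The Cartan subgroup of a node normalizes the centric group of elements of $S$ inducing inner automorphisms on all nodes. It therefore permutes $\mathcal Y$. It commutes with $Θ$ modulo $T$, so it normalizes each node. Let $B$ be generated by $T$ and these Cartan subgroups.

**Lemma 4.3.** *The non-zero weights of $T$ are exactly the positive roots, with the multiplicities prescribed by the nodes, and $C_T(Θ)=1$.*

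*Proof.* For each component $Δ$ we find $N_Δ⊴T$, normalized by the nodes of $Δ$, such that the weights of $T/N_Δ$ are the positive roots of $Δ$. In rank one, take $T_α$.

For adjacent $α,β$, the amalgam of $Y_αB$ and $Y_βB$ is a weak $BN$-pair modulo its core. By [DS, Theorem A] it is locally isomorphic to a group of Lie type of rank two. Let $N_{αβ}$ be the core in $T$. This deals with rank two.

Let $Δ$ have rank at least three. We claim that any two of its nodes lie in a common local group. For non-adjacent nodes this is Lemma 4.1. For adjacent nodes, a third node shows that one of them, say $Y_α$, acts non-trivially on $N_{αβ}$. The other $S$-conjugates of $N_{αβ}$ contain $B_α$ and $B_β$. So the intersection of all its conjugates is normalized by both nodes and contains $[N_{αβ},Y_α]$. Now Lemma 4.2 proves the claim.

Choose Weyl elements $n_α∈Y_α$ normalizing $Θ$. By the claim they satisfy the braid relations modulo $N_B(Θ)$. For $w$ in the Weyl group, let $T_w$ consist of the elements which stay in $T$ under successive conjugation by the $n_α$ in a reduced word for $w$. This does not depend on the word.

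If $ℓ(ws_α)>ℓ(w)$, the image of $T_w$ covers $U_α$. This follows by induction on $ℓ(w)$, writing $w=w'v$ with $v$ in a rank two subgroup and $w'$ minimal in its coset. So $T_w/T_{ws_α}$ is a root group for the corresponding root.

Put $N_Δ=T_{w_0}$ and $w=s_αw_0$. Comparing the two reduced factorizations of $w_0$ involving $w$ shows that $N_Δ=T_w∩T_α$ is $n_α$-invariant, and that $T_w$ covers $U_α$. So $N_T(N_Δ)$ covers each $U_α$, and its intersection with $T_α$ is $n_α$-invariant. The induction above, applied to $N_T(N_Δ)$, gives $N_Δ⊴T$.

Finally $B_α≤N_Δ$ for $α∉Δ$, so every node normalizes $\bigcap N_Δ$. The largest subgroup of $T$ with this property is normal in $G_0$ and in each $G_Y$. By Proposition 3.4 it is trivial. ∎

**Theorem 4.4.** *If $\mathcal F$ has no obstruction, it is the fusion system of a simple group of Lie type in characteristic $p$.*

*Proof.* By Lemma 4.3, $T$ is the direct product of subgroups $T_Δ$, and the weight spaces are root subgroups. Rank one components do not occur, since $Q_Y≠1$. Components of rank two are identified by [DS].

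In higher rank let $X_α=⟨U_α,U_α^{n_α}⟩$. The centralizer of $\ker α∩\ker β≤Θ$ shows that $⟨X_α,X_β⟩$ is a Levi complement of rank two. Adjacent pairs have Lie type, and the diagram is a spherical tree, so the types and fields are those of a group $G_Δ$ of Lie type. Diagonal and field automorphisms of $X_α$ extend to $⟨X_α,X_β⟩$ as needed to match the groups along the tree. So the amalgam of these Levi subgroups is that of $G_Δ$, up to centres.

The Sylow subgroup of $G_Δ$ is the amalgamated product of its standard rank two subgroups [Ti, DM]. It therefore maps onto $T_Δ$, and isomorphically by orders. This map respects the action of $X_α$ on $T_α∩T_Δ$, because that group is generated by its intersections with rank two subgroups.

So the nodes generate the saturated system $\mathcal E$ of $\prod G_Δ$ on $T$. In each generating group of Proposition 3.4, $T$ is a Sylow subgroup of its normal closure, whose fusion lies in $\mathcal E$, and the normalizer of $T$ permutes $\mathcal Y$. Hence $\mathcal E$ is weakly normal. By [Cr1] and simplicity, $\mathcal F=\mathcal E$ and there is one component. ∎

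## 5. The Sylow Subgroup above an Obstruction

Let $K$ be a block over $\mathbb F_q$, with $q=p^f$, and let $T_KH$ be a Borel subgroup. We call $H≅\mathbb F_q^×$ a *torus*. Write $V=O_p(K)=XZZ_0$ and $T_K=VU$. Here $Z_0=Z(K)=V'$, and $X,Z,U$ are copies of $\mathbb F_q$ on which $μ∈H$ acts as $μ^{-1},μ,μ^2$. Let $h∈H$ correspond to $λ$, and let $t$ be the involution in $H$. Weights refer to $h$.

**Definition 5.1.** Let $H$ act on a $p$-group $P≥T_K$, and put $R=C_P(T_KH)$. We say that $H$ *defines a chain* of length $m≥2$ on $P$ if there is an $H$-invariant subnormal series
$$E_0=XR,\quad E_1=VR,\quad E_2=T_KR,\quad\dots,\quad E_m=P$$
satisfying the following for $2≤k≤m$.

1. The *layer* $A_k=E_k/E_{k-1}$ is $\mathbb F_q$, with $μ$ acting as $μ^k$, except that $A_m$ may be a non-zero subgroup of this module.
2. $N_k=Rγ_3(E_k)$ is normal in $E_k$, the quotient is special with centre $A_{k-1}$, and $E_{k-1}/N_k=X×A_{k-1}$. The commutator map $A_k×X→A_{k-1}$ is multiplication.
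3. If $k<m$, then $E_{k+1}$ normalizes $N_k$ and centralizes that centre.

The *level* of a subgroup is the least $k$ such that $E_k$ contains it. An $X$-invariant subgroup of level $ℓ$ covers all layers below $ℓ$. So $H$ defines a chain on every $H$-invariant subgroup of level at least $2$ containing $X$.

Write $L_j=γ_j(P)/γ_{j+1}(P)$, $M=Rγ_2(P)$ and $\bar P=P/M$. Let $χ:L_2→A_{m-1}$ be the natural map. Put $ω=χ[\ ,\ ]$, a non-degenerate form on $\bar P$, and $\mathfrak a=[L_1,X]≤L_2$. The definition gives the following.

- **(F1)** The non-trivial $H$-factors of $L_1$, $L_2$ and $L_3$ lie in $X⊕A_m$, $A_{m-1}$ and $A_{m-2}$ respectively.
- **(F2)** The centralizer in $L_1$ of $x∈X^\#$ is the image of $E_{m-1}$, and equals the $ω$-orthogonal of $x$.
- **(F3)** $M$ commutes with $[L_1,H]$ in $L_2$, by (F1). It annihilates $\mathfrak a$ in $L_3$, by the Jacobi identity.
- **(F4)** If $m≥3$, a homomorphism $L_3→A_{m-2}$ sends $[c,xg]$ to $χ(c)x$, for $c∈L_2$, $x∈X$ and $g∈M$.

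**Lemma 5.2.** *Let $Σ$ be an $X$-invariant elementary abelian section of a chain $P$, and let $x∈X^\#$.*

1. *$[Σ,X,X,X]≤[Σ,x]$ and $\operatorname{rank}(x-1)≤2fp$. If $q=p$, then $x$ has at most one non-trivial Jordan block.*
2. *Suppose $Σ$ is an $H$-invariant section. If $X$ centralizes it, it has at most three weights. If $q=p$ and it comes from a subgroup not containing $X$, then $[Σ,H]$ lies in a cyclic $⟨x⟩$-submodule.*
3. *If $h^2$ acts on $P/Φ(P)$ as $λ^{-2}$, then $L_j=A_{m+1-j}$ for $2≤j≤14$.*

*Proof.* Let $Σ$ be a quotient of a subgroup $B$ of level $ℓ$. Then $B∩E_0$ centralizes $X$, and $B$ is generated by it and the iterated commutators with $x$ of elements of levels $ℓ$ and $ℓ-1$. When $q=p$, one element of level $ℓ$ suffices. Also $[B,X,X]$ has level at most $\max(ℓ-2,0)$. This gives (1) and (2).

In (3), $γ_{j+1}(P)$ covers all layers below the level of $γ_j(P)$. So $L_j$ is a section of that one layer. Comparing weights shows that the level drops by exactly one at each step. ∎

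If $P$ is normal in a larger $p$-group with a section $Σ$, then (1) applies to $[Σ,X]$.

**Lemma 5.3.** *If $N_P(VR)=T_KR$, then $H$ defines a chain on $P$, with $E_{k+1}=N_P(E_k)$ for $k≥1$.*

*Proof.* Suppose that $E_k$ is a chain and $I=N_P(E_k)/E_k≠1$. We use the notation above for $E_k$.

The image of $E_{k-1}$ in $L_1$ has weights $-1,0$, and no non-trivial element of $I$ normalizes it. So every eigen-element of $I$ has weight $k$ or $k+1$. Such an element preserves $\ker χ$, which has weight $0$ while $A_{k-1}$ has weight $k-1$. Hence $I$ preserves $ω$ up to automorphisms of its target, and acts on $\bar E_k$.

By (F2), $\bar X^g∩\bar X=0$ for $g∈I^\#$. So $A_k=\mathbb F_q$, and $J=[\bar E_k,I]$ is an $H$-invariant complement to the irreducible subgroup $\bar X$. The group $I$ centralizes $\bar E_k/J$. It also centralizes $J$. This is clear if $J$ is irreducible. Otherwise $C_H(J)≠1$ fixes no complement to $J$ except $\bar X$, and so $I=[I,C_H(J)]$.

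Thus $g$ sends $x$ to $x+φ_g(x)$, with $φ_g$ additive in $g$. Both $\bar X^g$ and $\bar X^{g^{-1}}$ are isotropic, so $φ_g(x)x'=φ_g(x')x$ and $ω(J,J)=0$. Hence $φ_g$ is a scalar. This identifies $I$ with a subgroup of $\mathbb F_q$ on which $μ$ acts as $μ^{k+1}$, and shows that $I$ centralizes $A_{k-1}$.

The weight argument applied to $M/[M,E_k]$ shows that $N_k$ is normalized by $I$. Finally, $E_{k+1}$ is abelian modulo the preimage of $J$, since $t$ inverts $\bar X$ and acts as $±1$ on $I$. Condition (2) for $k+1$ follows. ∎

**Lemma 5.4.** *Let $G=K_1⋯K_kT$ be an obstruction. Put $\hat H=\prod H_i$, $Q=O_p(G)$ and $W_0=Q\prod T_{K_i}$. In any local group, each $H_i$ defines a chain on each $\hat H$-invariant $p$-subgroup $P≥W_0$.*

*Proof.* We first show that $N_P(Q)=W_0$. Let $P_1$ be the normalizer of $W_0$ in $N_P(Q)$. Elements of $P_1∖W_0$ are conjugate into $T∖W_0$, so have degree at least $p-1$ on $Q/Φ(Q)$. Hence $[P_1,h_i]≤W_0$ for all $i$. The centralizer in $P_1$ of the $h_i$ is $\hat H$-invariant, so it centralizes the irreducible groups $X_i$ and $Z_i$. It therefore centralizes each $K_i/O_p(K_i)$, and lies in $Q$ because $T$ is a Sylow subgroup of $G(Q)$. So $P_1=W_0$.

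Now fix $K=K_i$, and put $E=VR$, $N=N_P(E)$ and $Q_1=C_Q(K)$. As $E$ is centric with weights in $[-1,1]$, the weights of $N$ lie in $[-2,2]$. Let $N^+$ be generated by the eigen-elements of positive weight. Then $[N^+,R]≤N^+∩E=Z$, and $N^+$ centralizes $E'≥Z_0$. So $N^+$ normalizes $ZQ_1$ and $Q_1C_E(ZQ_1/Z_0)$. The latter group normalizes $Q$, so it lies in $W_0$ and equals $Q$. Thus $N^+≤W_0$.

The same argument applies to negative weights, so $[N,h]≤T_K$. Finally $C_N(h)$ centralizes the irreducible groups $X,Z,U$, and so equals $R$. Lemma 5.3 applies. ∎

**Lemma 5.5.** *Suppose $H$ and $H'$ define chains on $P$. Either $[P,H']≤M$ and $[P,H]≤M'$, or $M=M'$ and $q=q'$.*

In the second case we call the tori *linked*.

*Proof.* Suppose that $X'≤M$ but $X≰M'$. Then $χ'(\mathfrak a)≠0$. If $m'≥3$, this contradicts (F3) and (F4). If $m'=2$, write some $x∈X$ as $τr'$, with $τ∈T_{K'}∖M'$ and $r'∈R'$. Choose $y∈T_{K'}$ with $χ'[y,τ]≠0$. Then $χ[y,x]≠0$ by (F2). But $[y,x]∈\mathfrak a'$, on which $χ$ vanishes. So $X'≤M$ if and only if $X≤M'$.

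Assume that these inclusions hold. By (F2) and (F3), $[L_1,H']$ lies in the isotropic image of $E_{m-1}$ and is $ω$-orthogonal to $M'$. It either equals $X'$ or supplements $M'$, so it lies in $M$. This and its symmetric version give the first outcome.

Otherwise let $B,B'$ be the images of $E_{m-1},E'_{m'-1}$ in $L_1$. By (F2) there are two cases.

(a) $X∩B'=0=X'∩B$. Then $q≤|L_1/B'|≤q'≤|L_1/B|≤q$, and $M/γ_2(P)=B∩B'=M'/γ_2(P)$.

(b) $[X,X']=0$ in $L_2$. Then $B=B'$. If $m≥3$, then (F3) and (F4) give $M'≤M$. If $m=2$, then $[M,L_1]≤[B,B]≤\ker χ'$, so $M≤M'$. In that case also $q=|L_1/B|≤q'$, which forces equality. Symmetry completes the proof. ∎

**Lemma 5.6.** *Let $P$ be normal and self-centralizing in a local group $G$. Take a $G$-invariant set of tori defining chains on $P$, and let $Θ_i$ be generated by its $i$-th linkage class. Then the $Θ_i$ commute modulo $O_p(G)$, and the kernel of $Θ_i$ on the corresponding quotient $\bar P$ lies in $O_p(G)$. The stabilizer of the class either*

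- *(a) acts semilinearly on $\bar P=\mathbb F_q^2$, or*
- *(b) fixes $\bar X$ and acts semilinearly on $\bar X$ and $A_{m-1}$.*

*In both cases the tori act linearly.*

*Proof.* Each torus centralizes its own $M/γ_2(P)$, so the first claims follow from Lemma 5.5.

Let $H,H'$ be linked, and suppose $A_m=\mathbb F_q$. We claim that $χ$ and $χ'$ have the same kernel on $\mathfrak a$. Both map $\mathfrak a$ onto $\mathbb F_q$. If $m≢1\pmod{p-1}$, then $|\mathfrak a|=q$ by (F1). Interchanging the tori if necessary, we may otherwise assume $m≡m'≡1$. Then $\mathfrak a∩\ker χ$ is annihilated by $X$ and $M$, and by $A_m$ for reasons of weight. So it lies in $\ker χ'$ by (F4).

It follows that the stabilizer preserves, up to automorphisms of the target, the determinant form on $\bar X⊕\bar X'$ if case (a) of Lemma 5.5 occurs. Otherwise it preserves the multiplication on $A_m×\bar X$. Automorphisms of these pairings are semilinear.

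If $A_m≠\mathbb F_q$, only case (b) occurs, so $E_{m-1}$ is invariant. We apply the argument to that subgroup. ∎

**Lemma 5.7.** *In Lemma 5.6, suppose that the tori are conjugate and that $p$ divides $|Θ_i/O_p(Θ_i)|$. Then $H$ is non-scalar on $\bar P$, and $Θ_i$ induces a transvection fixing one of its eigenlines.*

*Proof.* Case (a) holds. By Dickson's theorem, the image of $Θ_i$ has a normal subgroup $SL_2(q_0)$, and $H$ is non-scalar. The claim holds unless $H$ lies in a non-split torus for this subgroup. Then $q_0-1$ divides $m+1$, so $h$ is scalar.

Now $SL_2(q_0)$ acts on the lower central factors of $[P,h]$, which are given by Lemma 5.2(3). Let $ν$ generate the subgroup of order $q_0+1$ fixing the eigenlines of $H$. It centralizes $L_2$, so its eigenvalues on $L_4$ are Galois conjugates of $ν^{±2}$.

A non-trivial module for $SL_2(q_0)$ has two weights differing by a Galois conjugate of the root. This would give $±p^a±p^b≡p^c\pmod{(q_0+1)/2}$, which is impossible. So $L_4$ has only trivial composition factors, although $ν^2≠1$. ∎

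A *frame* is a local group $TΘ$ with Sylow subgroup $T$ and $W=O_p(TΘ)$, where $Θ$ is a $p'$-group generated by tori defining chains on $W$, and $WΘ$ is normal. Thus $W=C_T(WΘ/W)$.

**Lemma 5.8.** *Let $TΘ'$ be a frame. Let $TΘ$ be either a frame, or a group $S⟨θ_Y^S⟩$ with $T=S$ and $Y$ a node. Then $[W',Θ']≤W=O_p(TΘ)$.*

*Proof.* An element of order $p$ in $T∖W$ has two Jordan blocks of size $p$ on some section of $T$. In a frame, it permutes linkage classes or induces a field automorphism, and we use the two top factors of the normal closure of $X$. For a node, it permutes the conjugates of $Y$, and the characters of $⟨θ_Y^S⟩$ occur in pairs $±μ$. So $X'≤W$ if $q'=p$, by Lemma 5.2.

Suppose $q'>p$ and $X'≰W$. Then $X'$ acts non-trivially on $C_{WΘ/W}(x')$ for some $x'∈X'^\#$. By the $A×B$-lemma, this centralizer is faithful on $Σ/[Σ,x']$, where $Σ=W/Φ(W)$. But $X'$ has degree at most $4$ there, a contradiction.

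Let $D=[W',H']$ and $J=⟨X'^D⟩≤W$. The derived group of $D/J$ is centralized by $H'$, so $D/J$ has class at most $2$. The section $[J,D,D]Φ(J)/Φ(J)$ is centralized by $H'$ but is generated by commutators of odd weight, so it is trivial. Hence elements of $D$ have degree at most $6$ on $W/Φ(W)$, and lie in $W$. ∎

**Proposition 5.9.** *Suppose $\mathcal F$ has an obstruction. There is a frame $SΘ≤G_0$, with $S_0=O_p(SΘ)$ and $\hat D=[S_0,Θ]$, such that:*

1. *every obstruction has a conjugate with $T\hat H≤SΘ$;*
2. *if $\hat DO_p(G_0)≤P⊴S$, then $N_{G_0}(P)$ normalizes $\hat DΘ$.*

*Proof.* Take an obstruction as in Lemma 5.4. Let $W_1≥W_0$ be a $p$-group of largest order normalized by $T\hat H$ in a local group. Consider the centric subgroups $W$ normalized by $W_1T\hat H$ with $[W_1,\hat H]≤W≤W_1$. Choose one with a Sylow subgroup $T_1≥W_1T$ of $G(W)$ as large as possible, and then with $W$ maximal. The choice of $W_1$ gives $W=O_p(G(W))$.

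The normal closure of $\hat H$ in $G(W)/W$ is a $p'$-group. Otherwise the group of transvections in Lemma 5.7, together with its $T$-conjugates, would enlarge $W_1$. The centralizer in $T_1$ of this normal closure is $T\hat H$-invariant, so lies in $W_1$ and equals $W$. Thus we have a frame $T_1Θ_1$.

If $T_1≠S$, let $T_2>T_1$ be a Sylow subgroup of $G(T_1)$. By Lemma 5.8, the intersection of the $T_2$-conjugates of $W$ contains all conjugates of $[W,Θ_1]$. It is therefore self-centralizing in $T_1$, and centric by Lemma 3.1. This contradicts the choice of $T_1$. So $T_1=S$.

Next we show that frames over $S$ can be merged. Suppose $P_0⊴S$ contains $O_p(G_0)$, and that $[W_j,Θ_j]≤P_0≤W_j$ for some frames $SΘ_j$. The normal closure of the $Θ_j$ in $N_{G_0}(P_0)$ is then a $p'$-group modulo $O_p$. For otherwise Lemma 5.7 gives a non-scalar torus and an element of $S$ inducing a transvection on its quotient. That element normalizes the $p'$-group induced by $Θ_j$, and so centralizes it, which is impossible.

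Now choose $SΘ$ with $|Θ|$ maximal. Lemma 5.8 and merging give (1). For (2), let $P_0$ be the intersection of the $N_{G_0}(P)$-conjugates of $P∩S_0$. It contains $\hat D$, by Lemma 5.8 applied to $PΘ$ and its conjugates. Merging and maximality give $\hat DΘ⊴N_{G_0}(P_0)$. ∎

## 6. Fusion Systems with an Obstruction

We keep the frame of Proposition 5.9. Tori are taken in $Θ$, and $D=[S_0,H]$. By Lemma 5.5, a torus not linked to $H$ centralizes $HD$.

**Proposition 6.1.** *If a node $Y≰G_0$ is not a block, then $θ=θ_Y$ can be chosen to centralize $\hat DΘ$.*

*Proof.* By Lemma 5.8 and Proposition 5.9(2), we may assume that $θ$ normalizes $Θ$. Its weights lie in $[-3,3]$, so it fixes each linkage class and acts linearly. Hence $B=B_Y=[P,θ]$, where $P=S_Y∩S_0$. A $p'$-subgroup of $GL_2(q)$ with an element of projective order greater than $5$ is monomial, so $θ$ commutes with $H^2$.

Put $η=h^2$ and $D_0=[P,η]$, a chain of length $m$, say. We record weights of $(θ,η)$ as pairs $(s,k)$, with $k$ taken modulo $(p-1)/2$. For each weight $(2,e)$ of $Z(U_Y)$, Lemma 3.3 shows that
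$$σ_e:(s,k)↦(-s,k-se)$$
permutes the weights of $Q_Y$. Let $a,b$ be the $θ$-weights of the two factors of $D_0/Φ(D_0)$.

*Case 1: $a,b≤0$.* Then $D_0$ has no positive $θ$-weights, so $e=0$. Applying $σ_0$ shows that $θ$ centralizes $D_0$. It therefore centralizes $\bar P$, and so $HD$. It remains to exclude the other cases.

*Case 2: $a,b≥0$, not both zero.* The normal closure of a generator of positive weight lies in $B$ and contains $Z$. As $Q_Y$ is self-centralizing in $B$, it is not centralized by $η$, so it contains the $H^2$-irreducible group $Z$. So $Q_Y$ has a weight $(s,1)$ with $s>0$, and $se≡1$ for every $e$.

Thus $e≢0,-1,2$, and $(2,e)$ occurs in $D_0$ at level at least $2$. Taking normal closures, we get $s≥2$ and a weight $(s',2)$ with $s'≥2$. This weight lies in $Q_Y$, since $e≢2$. So $s'e≡2$, giving $s'=2s≥4$, a contradiction.

*Case 3: $ab<0$.* Suppose $H^2$ is scalar on $\bar D_0$. By Lemma 5.2(3) and the action of $H^2$, the sum $L_1⊕\dots⊕L_{14}$ is a graded filiform Lie algebra over $\mathbb F_q$. A single line of $L_1$ centralizes $L_2,\dots,L_{12}$, by [Ve], which holds in large characteristic in this fixed dimension. The $θ$-weights of these factors then form a non-constant arithmetic progression, which is impossible.

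So $θ$ fixes $\bar X$, say with weight $a$, and normalizes $E_{m-1}$. We repeat this down the chain. If $H^2$ is scalar on some $\bar E_k$ with $k<m$, conjugation by $C_{E_{k+1}}(H^2)$ makes $\bar X$ invariant under $θ$. The layers thus have $θ$-weights $b,b+a,b+2a,\dots$, so $m≤7$ and all our weights are small integers.

The negative generator lies in $Q_Y$, and hence so do all layers below $m$. The positive generator lies outside $Φ(P)$. It gives the only weight of $U_Y$ with $k≠0$, so it is central in $U_Y$. Hence $Y$ has type $A_1$. We cannot have $e=0$, as $σ_0$ would send the negative generator to a non-weight. So $U_Y$ is the image of the positive generator.

Suppose that this generator is $X$, so that $e=-1$. The layers have weights $(c-2k,k)$ for a constant $c$. Using $σ_{-1}$, all weights of $Q_Y$ with $s≠0$ lie on the line $s+2k=c$, each with multiplicity at most $f$. The natural factor of Lemma 3.3 makes $c$ odd and exhausts the weights $s=±1$. So it is the only non-central chief factor.

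Suppose instead that it is $A_m$, so that $b=2$ and $e=m$. Applying $σ_m$ to $(a,-1)$ gives $a=-1$. Applying it to $(-1,m-3)$ shows that $m≤3$, and it also excludes all weights $(s,0)$ with $s≠0$. Again there is a single non-central chief factor, and it is natural.

In both cases $Y$ is a block, contrary to hypothesis. ∎

Let $Q=O_p(G_0)$ and $V_0=Q/Φ(Q)$. From now on bars denote images in $G_0/Q$. Let $Λ_H$ be the smallest subnormal subgroup of $G_0$ containing $H$.

We say that $H$ has *permutation type* if $q=p$ and $Λ_H$ has a composition factor $W$ in $V_0$, of dimension greater than $p$, of one of the following kinds:

- $W$ is monomial of degree $n$, with the lines affording distinct characters of the diagonal subgroup;
- $W$ is the heart for a normal subgroup $\mathrm{Alt}(n)$ of the induced group.

In both cases we require $X$ to act as a $p$-cycle.

**Proposition 6.2.** *Suppose $H$ does not have permutation type. Let $g∈G_0$ be a $p'$-element centralizing $HD$, with $⟨S,g⟩$ $p$-solvable. Then $g$ centralizes $Λ=Λ_H$.*

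*Proof.* We start with two observations.

(i) Let $Λ'=⟨H^{Λ'}⟩$ be $g$-invariant with $O_p(Λ')≤S$. If $g$ centralizes $Λ'/O_p(Λ')$, then it centralizes $Λ'$. Indeed $[O_p(Λ'),H]≤D$, and $Λ'$ is generated by the $C_{Λ'}(g)$-conjugates of $H[O_p(Λ'),H]$.

(ii) Let $P≤S_0$ contain $QX$ and be invariant under $D$, $H$ and $g$. Let $N≥H$ be a $g$-invariant subgroup normalizing $P$, with $O_p(N)≤S$. Then $g$ centralizes the subnormal closure of $H$ in $N$. Here $P$ is a chain: if $m=2$, the $S$-conjugates of $Z_0ZU$ generate an abelian normal subgroup, which lies in $Q$ by Theorem 2.1. As $g$ centralizes $P/M$, we may apply Lemma 5.6 and (i).

Let $L=⟨X^Λ⟩$. We claim that $H$ normalizes $Q(S∩L)$ and that $g$ centralizes $\bar L$.

Assume the claim, and apply it also to tori not linked to $H$. It shows that $S∩L$ centralizes $Θ$ modulo $S_0$, so $P=Q(S∩L)≤S_0$. By the Frattini argument, $Λ$ is the product of $L$ and the subnormal closure of $H$ in $N_Λ(P)$. So (ii) and (i) finish the proof.

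*Components of Lie type.* Suppose $X$ acts non-trivially on such a component $K$, in one of the groups considered below. As $SΘ$ is $p$-solvable, $H$ normalizes the Sylow subgroup coming from $S$ in the product of these components. By Lemma 5.2(2), $h^6$ acts on $K$ diagonally, and it is non-trivial on some simple root group. So the image of $D$ contains the unipotent radical of a maximal parabolic subgroup. The centralizer of this radical in $\mathrm{Aut}(K)$ is a $p$-group [GLS, 2.6.5], so $g$ centralizes $K$.

*The claim for $q=p$.* Let $W$ be a $Λ$-composition factor of $V_0$ on which $x∈X^\#$ acts non-trivially, and let $Γ$ be the induced group. As $x$ has one non-trivial Jordan block, $W$ is absolutely irreducible.

In a system of imprimitivity, $x$ must move a summand. Otherwise Lemma 5.2(2) shows that $H$ fixes all summands, and so does $Γ$. Hence the summands are lines and $x$ is a $p$-cycle. This settles the case in which some normal subgroup is inhomogeneous.

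Otherwise the factors of $F^*(Γ)$ give a tensor decomposition. It is trivial, or is a product of two planes, in which case the factors are of Lie type. An extraspecial factor of degree $r^a$ would give $r^a≤4p$, since a quotient of two conjugates of $x$ is a non-central element of it. It would also give $p-1≤2a$, so it cannot occur. By Lemma 2.4, $F^*(Γ)$ is therefore of Lie type modulo scalars, or $W$ is a heart.

In the monomial and heart cases $\dim W≤p$, by hypothesis. Then $x$ has a single Jordan block and generates a Sylow subgroup of $Γ$. As $g$ centralizes $x$ and $[W,x]$, it centralizes $W$. Since $\bar L$ is faithful on the sum of these factors, the claim follows.

*The claim for $q>p$.* Lemma 5.2(1) has two consequences. As in Lemma 5.8, $X$ centralizes every $p'$-subgroup of $\bar G_0$ which it normalizes. Also it permutes no direct summands of a section of $S$ non-trivially, for it would then have degree $p$ on the coinvariants of some $x∈X^\#$. So $X$ centralizes $O_{p'}(\bar G_0)$ and normalizes every component.

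Let $K$ be a component not centralized by $X$. If $X$ acts innerly, let $Z_K$ be its projection on $K$. Otherwise let $Z_K$ be the centralizer of $X$ in $Ω_1Z(\bar S_0∩K)$, which is non-trivial by [Gro]. The product of the $Z_K$ over an $H$-orbit is centralized by $X$. So it has at most three weights, and its $H$-commutator has rank at most $2f$. Hence $h^6$ normalizes $K$ and $|H:N_H(K)|≤2f+1$. So $N_H(K)$ is irreducible on $X$, and $X$ is faithful on $K$.

By Lemma 2.4, $K$ is of Lie type, hearts being excluded by the argument on summands. Thus $L^*=⟨X^{G_0}⟩$ is of Lie type modulo $Q$. Both $Θ$ and $g$ normalize $P^*=Q(S∩L^*)$, and so $P^*≤S_0$. By (ii), $g$ centralizes the subnormal closure $Λ^*$ of $H$ in $N_{G_0}(P^*)$. As $Λ≤L^*Λ^*$, each component of $\bar L$ is a $Λ^*$-conjugate of one on which $X$ acts non-trivially. The claim follows. ∎

**Lemma 6.3.** *If $H$ has permutation type, then $\barΛ_H$ is faithful on $W$, and $A=O_p(Λ_H)$ is abelian and is generated by the conjugates of $[A,X]$.*

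*Proof.* On $W$, the element $x$ has a Jordan block of size $p$. By Lemma 5.2(2), $W$ is the only non-central factor of $V_0$ and of $A/Φ(A)$.

In the monomial case, the permutation group is primitive and contains a $p$-cycle conjugate to all its non-trivial powers. By Jordan's theorems it is $2$-transitive, and contains $\mathrm{Alt}(n)$ if $n≥p+3$. It is not affine, so the lines are canonical and are defined over $\mathbb F_p$. In all cases the multiplier of $\barΛ_H$ has order prime to $p$. So $A=[A,Λ_H]$ has head $W$.

Suppose $A'≠1$, and let $W_2$ be a simple quotient of $A'/γ_3(A)$.

In the heart case, $A/Φ(A)$ is a quotient of the sum-zero module, by Shapiro's lemma. The exterior square of that module is generated by a vector transforming as $\mathrm{sgn}⊗1$ under $\mathrm{Sym}(3)×\mathrm{Sym}(n-3)$. This character occurs neither in the permutation module nor in its sign twist. But $W_2$ is trivial or the heart for $\mathrm{Alt}(n)$, by Lemma 2.4, a contradiction.

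In the monomial case, let $χ_i$ be the diagonal characters. Index the support of $x$ by $\mathbb F_p$, with $t$ acting as $-1$, and let $∞$ be another index. The characters of $W_2$ are the $χ_iχ_j$ with $i≠j$. The only non-trivial $⟨x⟩$-orbit on them is $\{χ_aχ_∞\}$.

For $a≠0$, the character $χ_aχ_{-a}$ is fixed by $t$ but not by $x$, so it equals $χ_0χ_∞$. Translating, $χ_aχ_b$ depends only on $a+b$ when $a≠b$. So $χ_{a+1}/χ_a$ is constant and has order dividing $p$. It is therefore trivial, a contradiction. ∎

**Lemma 6.4.** *Let $H$ have permutation type. Then $θ$, as in Proposition 6.1, centralizes $Λ_H$. A torus $H'$ not linked to $H$ either centralizes $Λ_H$, or has permutation type with the same $W$ and $O^{p'}(Λ_{H'})=O^{p'}(Λ_H)$.*

*Proof.* Suppose $B≤S_0$ centralizes $D$ and $W$. By Lemma 6.3 it centralizes $\barΛ_H$ and $A$, so $B'$ centralizes $Λ_H$. If $g$ centralizes $HD$ and $[A,g]≤B'$, then $g$ centralizes $W$, and hence $Λ_H$ by observation (i) in Proposition 6.2.

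Since $θ$ has bounded weights, it permutes no coordinates of $W$. So $B=B_Y$ centralizes $W$, and $[A,θ]≤Z(B)$. By Lemma 3.3, the non-zero weights of $Z(B)$ are positive and lie in $B'$. This deals with $θ$.

Suppose $X'$ centralizes $W$. If $m'≥3$, take $B=⟨X'^{S_0}⟩$. If $m'=2$, take $B=[S_0,H']$, which has degree at most $4$ on $W$ and so centralizes it. In both cases $X'$ centralizes $A$, so $[A,H']$ lies in the bottom layer of the chain of $H'$, and hence in $B'$.

Otherwise $q'=p$ and $X'$ is a $p$-cycle on $W$, by Lemma 5.2(1). Now $W$ is a direct summand of a chief factor of $G_0$. Having a free block on $W$, the group $X'$ centralizes the complementary summand and all other chief factors of $V_0$. So $\bar X'$ is conjugate to $\bar X$ in $\barΛ_H$, and the last outcome follows. ∎

**Theorem 6.5.** *If $\mathcal F$ has an obstruction, then Theorem B holds. Moreover, either $\mathcal F$ is uniserial, or all tori have permutation type with the same $W$, and $n≥2p$.*

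*Proof.* Call two tori *equivalent* if they are linked, or have permutation type with the same $W$. If $W$ belongs to two unlinked tori, then $n≥2p$. Any further torus is unlinked to one of these, so Lemma 6.4 shows that tori linked to them also belong to $W$. So we have an equivalence relation.

Let $Λ_c$ be generated by the $Λ_H$ in a class $c$. By Proposition 6.2 and Lemma 6.4, inequivalent tori centralize each other's subnormal closures. These closures therefore normalize each other, and so commute.

The product $Λ=\prod Λ_c$ is the subnormal closure of $\hat DΘ$. Let $N_{i+1}=⟨Λ^{N_i}⟩$, starting from $N_0=G_0$. Each $N_i$ is $S$-invariant. The Frattini argument and Proposition 5.9(2), applied to $Q(S∩N_{i+1})$, show that $Λ⊴N_{i+1}$ implies $Λ⊴N_i$. So $Λ⊴G_0$, and in the same way $G_0$ permutes the $Λ_c$.

Let $C=C_S(Λ)$. It is strongly closed in $G_0$, and contains $B_Y$ for every node $Y≰G_0$ that is not a block. In an obstruction placed as in Proposition 5.9, $C∩T$ centralizes each $T_{K_i}H_i$, and so each $K_i$. By Proposition 3.4, $C$ is strongly closed. As $Θ$ centralizes it, Lemma 3.5 gives $C=1$. So every node outside $G_0$ is a block, and Theorem B follows.

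Now $S∩Λ$ is the direct product of the groups $T_c=S∩Λ_c$, and is strongly closed. Every generating morphism sends subgroups of the $T_c$ into these groups according to a permutation of the classes. Every centric radical subgroup contains $Z(S∩Λ)$.

So on the linking locality whose objects are the centric subgroups meeting every $T_c$, this permutation defines a homomorphism. Its kernel is a non-trivial partial normal subgroup. By [CH] and simplicity, the homomorphism is trivial. Each $C_S(Λ_c)$ is then strongly closed as before, and hence trivial. So there is one class.

If all tori are linked, every obstruction has one block, and $S/S_0$ acts faithfully by field automorphisms. As $T=N_S(O_p(G))$, we have $O_p(G)=VC_{S_0}(T_KH)$. Lemmas 5.3 and 5.4 now show that $\mathcal F$ is uniserial. ∎

## 7. Fusion Systems Related to Alternating and Linear Groups

We now assume the second outcome of Theorem 6.5. Let $H$ be the torus of a block $K$ in an obstruction. Put $Λ=Λ_H$ and $A=O_p(Λ)$, and let $p^k$ be the exponent of $A$.

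Let $e$ be the exponent of the group of ratios of diagonal entries in $O^{p'}(\barΛ)$, taking $e=1$ for the heart. Choose a prime $r$ of order $e$ modulo $p$ with $p^k\,\|\,r^e-1$. We compare $\mathcal F$ with the systems $\mathcal F^♮$ in Table 1.

*Table 1. The comparison systems.*

| $V$ | $e$ | $\barΛ$ | $\mathcal F^♮$ |
|---|---|---|---|
| $p^2$ | $p-1$ | index $2$ in $C_{p-1}≀\mathrm{Sym}(n)$ | that of $\mathrm{Alt}(pn)$ |
| $p^{1+2}_+$ | $>1$ | $G(e,e,n)$ | $O^{p'}$ of that of $GL_{en}(r)$ |
| $p^{1+2}_+$ | $1$ | $\mathrm{Sym}(n)$ | that of a $p$-extension of $PSL_n(r)$ in $PGL_n(r)$ |

Let $A^♮$ be the subgroup generated by the $p$-cycles of the Sylow subgroup in the first row, and the $p$-part of the maximal torus in the others. We use the following consequence of [AF, Ru].

The automizer of $A^♮$ in $\mathcal F^♮$ is the group in the third column. The system $\mathcal F^♮$ is generated by the normalizer of $A^♮$ and by diagonal actions of $SL_2(p)$ on subgroups $V_1⋯V_jC$. Here the $V_i$ belong to standard blocks $V{:}SL_2(p)$, lying in $\mathrm{Alt}(p^2)$ or $SL_p(r^e)$, with disjoint supports. The group $C$ permutes these blocks, and $V_1⋯V_jC_C(V_1⋯V_j)$ is centric.

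**Lemma 7.1.** *For a row of Table 1, $SΛ$ is a model for $N_{\mathcal F^♮}(A^♮)$, and is normal in $G_0$. Under this identification, the Borel subgroups of the blocks in all obstructions are standard.*

*Proof.* Suppose $W$ is monomial. Modulo diagonal matrices of order dividing $e$, the group $O^{p'}(\barΛ)$ acts monomially with perfect point stabilizer. So in a suitable basis it is $G(e,e,n)'$, and $x$ is a permutation matrix. Coprime action gives $A≅(\mathbb Z/p^k)^n$.

By Lemma 5.2(2), $h$ fixes the coordinates outside the support of $x$. On the support it is $λ^ε$ times a $(p-1)$-cycle. As $C_A(x)≤ZR$, either $ε=1$, $k=1$ and $V$ is abelian, or $ε=0$ and $V$ is extraspecial. Taking normal closures gives the first two rows.

Suppose $W$ is the heart. Then $h$ is a $(p-1)$-cycle on each heart factor of $A$, so $\barΛ=\mathrm{Sym}(n)$. The other factors are trivial, since $H$ is conjugate to an unlinked torus. For a transposition $(i\,j)$, the group $[A,(i\,j)]$ is cyclic and is centralized by $\mathrm{Sym}(n-2)$. Choose generators $a_{ij}$ equivariantly. Then $a_{12}+a_{23}+a_{31}=0$, because the sign character of $\mathrm{Sym}(3)$ does not occur in $A$.

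So $A$ is a quotient of the $p$-adic root lattice $\mathsf L$ of type $A_{n-1}$. By the proof of Theorem 6.5, $C_A(Λ)=1$. Hence $A=\mathsf L/(\mathsf L∩p^k\mathsf L^*)$, where $\mathsf L^*$ is the weight lattice.

In all cases, the exact sequences of the permutation module and coprime action give $H^2(\barΛ,A)=0=H^1(XH,A)$. So $Λ$ splits and $T_KH$ is standard.

Next let $R^*$ be a Sylow subgroup of $C_{G_0}(VH)$ containing $C_{O_p(G)}(K)$, where $G$ is our obstruction. We claim that $K$ acts on $VR^*$, centralizing $R^*$. Suppose this holds for $R'<R^*$, with $VR'$ centric. In $G(VR')$, an element $g∈N_{R^*}(R')$ commutes with $K$ modulo $Z(VR')$. So $K$ normalizes $VR'⟨g⟩$. Coprime action of $t$ shows that $K$ centralizes $R'⟨g⟩$, and the claim follows.

If both values of $ε$ occurred, we could conjugate the two blocks so that they share $X$. The block with $ε=0$ would then conjugate the centric subgroup $VR^*$ of the other to a subgroup centralized by $[A,X]$ and not containing it. This is impossible. So all obstruction tori lie in $Λ$, and Table 1 shows that $Λ⊴G_0$. As in Theorem 6.5, $C_S(Λ)=1$.

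Now $S$ acts on $A$ through $\barΛ$ and scalars congruent to $1$ modulo $p$. The scalar part is a homomorphism vanishing on the focal subgroup, so it is trivial. Hence $SΛ=C_S(A)Λ⊴G_0$.

The quotient $C_S(A)/A$ embeds in $H^1(\barΛ,A)$. This group vanishes unless $e=1$ and $p\mid n$, when it is $(\mathsf L^*/p^k\mathsf L^*)/A$. Its subgroups correspond to the $p$-extensions of $PSL_n(r)$ in $PGL_n(r)$. ∎

**Theorem 7.2.** *In the second outcome of Theorem 6.5, $\mathcal F$ is as in (2) or (3) of Theorem A.*

*Proof.* An obstruction $K_1⋯K_jT$ is determined by $T\hat H$ and the subgroups $V_i$, because the relevant isomorphisms of Borel subgroups extend uniquely to the blocks. By Lemma 7.1, its fusion therefore lies in $\mathcal F^♮$.

The group $\mathrm{Aut}_{\mathcal F}(S)$ normalizes $SΛ$ and permutes the standard Borel subgroups, so it preserves $\mathcal F^♮$. By [OR, §2], the system $\mathcal F^+=⟨\mathcal F^♮,\mathrm{Aut}_{\mathcal F}(S)⟩$ is saturated, and contains $\mathcal F^♮$ as a normal subsystem of index prime to $p$. By Theorem B, $\mathcal F≤\mathcal F^+$.

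Conversely, the claim in the proof of Lemma 7.1 shows that $\mathcal F$ contains the action of a single standard block on $VR^*$. So each generator of $\mathcal F^♮$ on a subgroup $V_1⋯V_jC$ restricts to a morphism of $\mathcal F$ on the centric normal subgroup $V_1⋯V_jC_C(V_1⋯V_j)$. By the extension axiom this restriction extends in $\mathcal F$. In $\mathcal F^+$, such extensions are unique up to conjugation by the centre of the centric subgroup. So the generator lies in $\mathcal F$.

Thus $\mathcal F=\mathcal F^+$. By simplicity $\mathcal F=\mathcal F^♮$, and in the last row the group is $PSL_n(r)$. ∎

Theorems 4.4, 6.5 and 7.2 together prove Theorems A and B.
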